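\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ze}{\zeta}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
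\newtheorem*{mthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\begin{document}

\title{\Large\bf A tensor equivalence for the Yangians associated with\\
$\osp(1|2n)$ and $\sll(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the monoidal category of all finite-dimensional representations of the Yangian of the Lie superalgebra $\osp_{1|2n}$ is equivalent to that of the Yangian of the Lie algebra $\sll_{2n+1}$. The equivalence preserves the underlying vector spaces. Its restriction to simple objects recovers Molev's classification by Drinfeld polynomials.
\end{abstract}

\section{Introduction}\label{sec:int}

By a theorem of Drinfeld~\cite{d:nr}, tuples of monic polynomials label the finite-dimensional irreducible modules over the Yangian of a simple Lie algebra. Molev~\cite{m:ry} proved the corresponding theorem for $\Y(\osp_{1|2n})$, starting from his analysis \cite{m:ro} of the case $n=1$. The other orthosymplectic Yangians were studied in \cite{m:ac}, \cite{m:rd} and \cite{mr:rb}, and Huang and Lu~\cite{hl:fd} recently completed the classification. These theorems list the simple objects, but do not determine their dimensions, extensions or tensor products. For $n=1$, an explicit family of modules and sufficient conditions for the irreducibility of their tensor products are given in \cite{m:ro}.

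Here we determine the whole monoidal category of finite-dimensional $\Y(\osp_{1|2n})$-modules: it is the category of finite-dimensional $\Y(\sll_{2n+1})$-modules. Thus dimensions, submodule lattices, extension groups and tensor product multiplicities are all given by type $A$. The closest earlier indication known to us comes from the analytic Bethe ansatz, where Tsuboi~\cite{t:fq} obtains orthosymplectic transfer matrix eigenvalues by folding general linear ones; see also \cite{t:ab}.

The method owes much to Gautam and Toledano Laredo. Splitting currents according to their poles and correcting them by Cartan factors is the idea behind their functor from Yangians to quantum loop algebras \cite{gt:ya}. In \cite{gt:mt} they make that functor compatible with the deformed Drinfeld tensor products by an abelian twist. For simple Lie algebras, the Drinfeld and standard tensor products are related by a triangular twist, as shown by Gautam, Toledano Laredo and Wendlandt~\cite{gtw:mr}; cf.~\cite{ekp:wf}. The triangular twists have poles in the deformation parameter. We show that the poles coming from our two algebras cancel, so that the equivalence respects the standard tensor product of every pair of modules. The classification theorems of \cite{m:ro} and \cite{m:ry} are not used.

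To state the result, put $N=2n+1$ and write $\Rep$ for the category of finite-dimensional modules. Such a module over $\Y(\osp_{1|2n})$, or over the extended Yangian $\X(\osp_{1|2n})$, has a canonical $\ZZ_2$-grading, which we use to form tensor products. For both types of Yangians, with the conventions of Section~\ref{sec:def}, the Drinfeld polynomials of a highest weight $\la(u)$ are defined by
\begin{equation}\label{drin}
\frac{\la_{i+1}(u)}{\la_i(u)}=\frac{P_i(u+1)}{P_i(u)}.
\end{equation}
Let $\Omega=\{\ze\in\CC\mid 0\leqslant{\rm Re}\,\ze<1/2\}$. Any monic polynomials $P_1(u),\dots,P_n(u)$ factor uniquely as
\begin{equation}\label{unfold}
P_i(u)=Q_i(u)\,Q_{N-i}(u+n-i+1/2),
\end{equation}
where $Q_1(u),\dots,Q_{2n}(u)$ are monic with roots in $\ZZ+\Omega$. Let $P^\circ_j(u)$ be obtained from $Q_j(u)$ by replacing each root $r+\ze$, where $r\in\ZZ$ and $\ze\in\Omega$, with $r+2\ze$. This is a bijection between $n$-tuples and $2n$-tuples of monic polynomials.

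\begin{mthm}
For every $n\geqslant1$ there is an equivalence of $\CC$-linear monoidal categories
\[
\Phi:\Rep\Y(\osp_{1|2n})\longrightarrow\Rep\Y(\sll_{2n+1})
\]
which is the identity on underlying vector spaces and linear maps. It extends to a monoidal equivalence $\Rep\X(\osp_{1|2n})\to\Rep\Y(\gl_{2n+1})$. The irreducible module with Drinfeld polynomials $(P_1(u),\dots,P_n(u))$ is sent to the irreducible module with Drinfeld polynomials $(P^\circ_1(u),\dots,P^\circ_{2n}(u))$.
\end{mthm}

\section{Definitions and preliminaries}\label{sec:def}

We use the conventions of \cite{m:ry}. For $1\leqslant i\leqslant N$ put $i'=N+1-i$. The parity $\bar\imath$ is $0$ for $i=n+1$ and $1$ otherwise. Put $\theta_i=1$ for $i\leqslant n+1$ and $\theta_i=-1$ otherwise. In terms of the matrix units of $\End\CC^{1|2n}$, let
\[
R(u)=1-\frac Pu+\frac{Q}{u+n+1/2},
\]
where $P=\sum e_{ij}\ot e_{ji}(-1)^{\bar\jmath}$ and $Q=\sum e_{ij}\ot e_{i'j'}(-1)^{\bar\imath\bar\jmath}\theta_i\theta_j$. The {\em extended Yangian} $\X=\X(\osp_{1|2n})$ of \cite{aacfr:rp} is generated by the coefficients of series $t_{ij}(u)=\delta_{ij}+\sum_{r\geqslant1}t_{ij}^{(r)}u^{-r}$ of parity $\bar\imath+\bar\jmath$. The matrix $T(u)=[t_{ij}(u)]$, identified with $\sum e_{ij}\ot t_{ij}(u)(-1)^{\bar\imath\bar\jmath+\bar\jmath}$, is subject to
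\[
R(u-v)\,T_1(u)\,T_2(v)=T_2(v)\,T_1(u)\,R(u-v).
\]
The coproduct is $\Delta\,t_{ij}(u)=\sum_l t_{il}(u)\ot t_{lj}(u)$. The {\em Yangian} $\Y=\Y(\osp_{1|2n})$ is the Hopf subalgebra fixed by all rescalings of $T(u)$ by scalar series with constant term $1$.

Taking all parities to be zero and $R(u)=1+P/u$ gives $\X^\circ=\Y(\gl_N)$ and $\Y^\circ=\Y(\sll_N)$. This is the definition in \cite{m:yc} with $u$ replaced by $-u$. The superscript $\circ$ will always refer to type $A$. The statements of this section apply to both $\Y$ and $\Y^\circ$.

The center ${\rm Z}$ of $\X$ is freely generated by the coefficients of a series $c(u)$ with constant term $1$, and
\begin{equation}\label{center}
\X={\rm Z}\ot\Y,\qquad \Delta\,c(u)=c(u)\ot c(u);
\end{equation}
see \cite{aacfr:rp} and \cite[Sec.~2]{mr:gg}. In type $A$ this series is the quantum determinant \cite[Ch.~1]{m:yc}.

Let $I=\{1,\dots,n\}$ and $I^\circ=\{1,\dots,2n\}$. Put $|i|=1$ for the node $i=n$ of $I$, and $|i|=0$ for all other nodes of $I$ and all nodes of $I^\circ$. Set
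\[
C_{ij}=2\delta_{ij}-\delta_{i,j+1}-\delta_{i,j-1},\qquad
\vp_{ij}(w)=\frac{w+C_{ij}/2}{w-C_{ij}/2},
\]
with one exception: for the odd node,
\[
C_{nn}=1,\qquad \vp_{nn}(w)=\frac{(w+1)(w-1/2)}{(w-1)(w+1/2)}.
\]
In all cases $\vp_{ij}(w)=1+C_{ij}w^{-1}+\cdots$ and $\vp_{ij}(w)\vp_{ji}(-w)=1$.

Write $T(u)=F(u)H(u)E(u)$, where $F(u)=[f_{ij}(u)]$ is lower unitriangular, $E(u)=[e_{ij}(u)]$ is upper unitriangular, and $H(u)$ is diagonal with entries $h_i(u)$. For $i\in I$ put $u_i=u+(i-1)/2$ and
\[
k_i(u)=h_i(u_i)^{-1}h_{i+1}(u_i),\qquad
x_i^+(u)=e_{i,i+1}(u_i),\qquad
x_i^-(u)=(-1)^{|i|}f_{i+1,i}(u_i).
\]
Expand $k_i(u)=1+\sum_{r\geqslant0}k_{ir}u^{-r-1}$ and $x_i^\pm(u)=\sum_{r\geqslant0}x^\pm_{ir}u^{-r-1}$. The parity of $x_{ir}^\pm$ is $|i|$, and brackets denote supercommutators. Define $x_i^\pm[g]$ linearly in $g\in\CC[v]$ by $x_i^\pm[v^r]=x^\pm_{ir}$.

We will use the following parts of the Gaussian presentations and their Poincar\'e--Birkhoff--Witt theorems. For $\Y$ they are due to Molev and Ragoucy \cite[Secs.~4 and 5]{mr:gg} and to Frassek and Tsymbaliuk~\cite{ft:oy}. For $\Y^\circ$ see \cite{bk:pp} and \cite[Sec.~3.1]{m:yc}.

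\begin{prop}\label{prop:gauss}
The following relations hold, with $\vp_{ij}(u-v)^{\pm1}$ expanded in $\CC[v][[u^{-1}]]$:
\begin{gather}
[k_{ir},k_{jl}]=0,\qquad [x^+_{ir},x^-_{jl}]=\delta_{ij}\,k_{i,r+l},\label{rel1}\\
k_i(u)\,x_j^\pm[g]\,k_i(u)^{-1}=x_j^\pm\big[\vp_{ij}(u-v)^{\pm1}g(v)\big].\label{rel2}
\end{gather}
The $k_{ir}$ freely generate a commutative subalgebra $\Y^0$. If $\Y^\pm$ is the subalgebra generated by the $x^\pm_{ir}$, then multiplication $\Y^-\ot\Y^0\ot\Y^+\to\Y$ is bijective.\qed
\end{prop}

Let $\wt\Y$ be the algebra defined by \eqref{rel1} and \eqref{rel2} alone. In it $[k_{i0},x^\pm_{jr}]=\pm C_{ij}x^\pm_{jr}$. Therefore the element
\[
\varrho=\sum_{i\in I}\frac{i(N-i)}{2}\,k_{i0}
\]
satisfies $[\varrho,x^\pm_{jr}]=\pm x^\pm_{jr}$. An element or operator $y$ has {\em degree} $d$ if $[\varrho,y]=d\,y$. In $\X$, the series $t_{ij}(u)$ has degree $j-i$. Put
\[
(\mathsf e_i,\mathsf f_i)=(x^+_{i0},x^-_{i0})\quad\text{if }|i|=0,\qquad
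(\mathsf e_i,\mathsf f_i)=\big((x^+_{i0})^2,-(x^-_{i0})^2\big)\quad\text{if }|i|=1.
\]
The relations of $\wt\Y$ show that $(\mathsf e_i,k_{i0},\mathsf f_i)$ is an $\sll_2$-triple. So $k_{i0}$ is diagonalizable with integer eigenvalues on every finite-dimensional module.

\begin{lem}\label{lem:van}
Let $M$ be a finite-dimensional $\wt\Y$-module. An operator on $M$ of positive degree which commutes with all $\mathsf f_i$ is zero. So is an operator of negative degree which commutes with all $\mathsf e_i$.
\end{lem}

\begin{proof}
The common centralizer of the $\mathsf f_i$ in $\End M$ is stable under each ${\rm ad}\,k_{j0}$. By $\sll_2$-theory, the eigenvalues of ${\rm ad}\,k_{j0}$ on it are nonpositive. The same holds for ${\rm ad}\,\varrho$, because the coefficients of $\varrho$ are positive. The second assertion is symmetric.
\end{proof}

It is a familiar principle that Serre relations hold automatically on integrable modules; cf.~\cite[Sec.~2]{gt:ya}. We need it in the following form.

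\begin{prop}\label{prop:auto}
The action of $\wt\Y$ on any finite-dimensional module factors through $\Y$.
\end{prop}

\begin{proof}
The relations give $\wt\Y=\wt\Y^-\wt\Y^0\wt\Y^+$, with the evident notation. By Proposition~\ref{prop:gauss}, the kernel of $\wt\Y\to\Y$ is generated by the kernels $\mathcal I^\pm$ of $\wt\Y^\pm\to\Y^\pm$. These are graded by degree and parity, and $\mathcal I^+_0=0$. Take a homogeneous $y\in\mathcal I^+_d$ with $d>0$. The element $[x^-_{i0},y]$ lies in $\wt\Y^0\wt\Y^+_{d-1}$ and vanishes in $\Y$, so it lies in $\wt\Y^0\mathcal I^+_{d-1}$. By induction on $d$ it acts as zero. Hence the operator $y$ commutes with all $\mathsf f_i$, and it vanishes by Lemma~\ref{lem:van}. The argument for $\mathcal I^-$ is the same.
\end{proof}

In the orthosymplectic case $\sum_i i\,C_{ij}=|j|$. Hence
\begin{equation}\label{sigma}
\si=\exp\Big(\pi\sqrt{-1}\,\sum_{i=1}^n i\,k_{i0}\Big)
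\end{equation}
is an involution on every finite-dimensional module, and it makes the module $\ZZ_2$-graded. This is the canonical grading. An arbitrary graded module is the direct sum of a canonically graded module and the parity shift of one, so no representations are lost by this choice. The elements $k_{i0}$ and $x^\pm_{i0}$ are primitive. In particular, a tensor product of canonically graded modules is canonically graded. Tensor products of {\em operators} will be ordinary ones, so an element $a\ot b\in\Y\ot\Y$ with $b$ odd acts as the operator $a\si\ot b$.

Let $\Dc_d\subset(\X\ot\X)[[u^{-1}]]$ consist of the series whose terms have degree at least $d$ in the first factor.

\begin{lem}\label{lem:cop}
We have
\begin{align*}
\Delta\,k_i(u)&\in k_i(u)\ot k_i(u)+\Dc_1,\\
\Delta\,x^+_i(u)&\in 1\ot x_i^+(u)+x_i^+(u)\ot k_i(u)+\Dc_2,\\
\Delta\,x^-_i(u)&\in x_i^-(u)\ot1+k_i(u)\ot x_i^-(u)+\Dc_1.
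\end{align*}
\end{lem}

\begin{proof}
Omit $u$, and use superscripts for the two tensor factors. Let $\wt F\wt H\wt E$ be the Gauss decomposition of $G=E^{[1]}F^{[2]}$. Since $\Delta T=T^{[1]}T^{[2]}$,
\[
\Delta F=F^{[1]}H^{[1]}\wt F(H^{[1]})^{-1},\qquad
\Delta H=H^{[1]}\wt HH^{[2]},\qquad
\Delta E=(H^{[2]})^{-1}\wt EH^{[2]}E^{[2]}.
\]
The entries $G_{ij}=\sum_{l\geqslant i,j}e_{il}\ot f_{lj}$ lie in $\Dc_0$, and $G\equiv F^{[2]}$ modulo $\Dc_1$. Thus $\wt F\equiv F^{[2]}$ and $\wt H\equiv1$ modulo $\Dc_1$. For $i<j$ we have
\[
\wt H_i\wt E_{ij}+\sum_{l<i}\wt F_{il}\wt H_l\wt E_{lj}=G_{ij}\in\Dc_{j-i}.
\]
Induction on $i$ gives $\wt E_{ij}\in\Dc_{j-i}$, and then $\wt E_{i,i+1}\equiv e_{i,i+1}\ot1$ modulo $\Dc_2$. Substituting these congruences proves the lemma.
\end{proof}

\section{Finite-dimensional representations}\label{sec:fd}

We begin by labelling the possible poles of the currents of both algebras by a single set. Let $\Gamma$ consist of the triples $p=(j,m,\ze)\in I^\circ\times\ZZ\times\Omega$ with $j+m$ odd. Put
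\[
i_p=\min(j,N-j),\quad a_p=\ze+m/2,\qquad\qquad i^\circ_p=j,\quad a^\circ_p=2\ze+m/2,
\]
and $|p|=|i_p|$. The maps $p\mapsto(i_p,a_p)$ and $p\mapsto(i^\circ_p,a^\circ_p)$ are bijections onto $I\times\CC$ and $I^\circ\times\CC$; for the first one, note that $j$ and $N-j$ have opposite parities.

Let $L$ be the free abelian group on $\Gamma$. For $q=(j,m,\ze)$ define $\al_q=\sum_p\ve_{pq}\,p\in L$ by
\[
\al_q=(j,m-2,\ze)-(j,m+2,\ze)+\sum_{l\in I^\circ,\ l=j\pm1}\big((l,m+1,\ze)-(l,m-1,\ze)\big).
\]
The same integers $\ve_{pq}$ describe the functions $\vp$ of both algebras:
\begin{equation}\label{key}
\vp_{i,i_q}(u-a_q)=\prod_{p:\ i_p=i}(u-a_p)^{\ve_{pq}},\qquad
\vp^\circ_{j,i^\circ_q}(u-a^\circ_q)=\prod_{p:\ i^\circ_p=j}(u-a^\circ_p)^{\ve_{pq}}.
\end{equation}
Both identities are read off from the definitions. The extra factor $(w-1/2)/(w+1/2)$ in $\vp_{nn}(w)$ appears because the adjacent nodes $n,n+1\in I^\circ$ both lie over $n\in I$. Expanding at infinity gives, for either algebra,
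\begin{equation}\label{sums}
\sum_{p:\ i_p=i}\ve_{pq}=0,\qquad \sum_{p:\ i_p=i}\ve_{pq}\,a_p=-C_{i,i_q}.
\end{equation}

The currents act on a finite-dimensional module $M$ by rational functions, by the usual argument; cf.~\cite{gt:ya}. Indeed, $\log\vp_{ii}(w)=C_{ii}w^{-1}+O(w^{-3})$. So by \eqref{rel2}, the coefficient $\tau$ of $u^{-2}$ in $C_{ii}^{-1}\log k_i(u)$ satisfies $[\tau,x^\pm_{ir}]=\pm x^\pm_{i,r+1}$. Hence $x_i^\pm(u)=(u\mp{\rm ad}\,\tau)^{-1}x^\pm_{i0}$ and $k_i(u)=1+[x_i^+(u),x^-_{i0}]$ are rational.

Let $\Ec_p(z)$ and $\Fc_p(z)$ be the polar parts at $z=0$ of $x^+_{i_p}(a_p+z)$ and $x^-_{i_p}(a_p+z)$. We regard them as Laurent series modulo power series, so they can be multiplied by elements of $(\End M)[[z]]$. Let $\Kc_p(z)$ be the full Laurent expansion of $k_{i_p}(a_p+z)$. For $g\in\CC[[z]]$ put
\[
\Ec_p[g]=\Res_z g(z)\Ec_p(z),\quad
\Fc_p[g]=\Res_z g(z)\Fc_p(z),\quad
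\nu_p[g]=\Res_z g(z)\Kc_p'(z)\Kc_p(z)^{-1}.
\]
We call these the {\em local operators}. The argument of $\nu_p$ will usually be written as a series in $y$. The next lemma applies to both $\Y$ and $\Y^\circ$.

\begin{lem}\label{lem:loc}
This construction identifies the $\Y$-module structures on a finite-dimensional space $M$ with the families $(\nu_p,\Ec_p(z),\Fc_p(z))_{p\in\Gamma}$, zero for all but finitely many $p$, which satisfy the following conditions.
\begin{enumerate}
\item[\rm(i)] The linear maps $\nu_p:\CC[[y]]\to\End M$ vanish on $y^r\CC[[y]]$ for large $r$, and all their values commute. The operator $\nu_p[1]$ is diagonalizable with integer eigenvalues, and $\nu_p[y^r]$ is nilpotent for $r\geqslant1$.
\item[\rm(ii)] $[\nu_p[g],\Ec_q(z)]=\ve_{pq}\,g(z)\Ec_q(z)$ and $[\nu_p[g],\Fc_q(z)]=-\ve_{pq}\,g(z)\Fc_q(z)$.
\item[\rm(iii)] $[\Ec_p[g],\Fc_q[h]]=\delta_{pq}\Res_z g(z)h(z)\Kc_p(z)$, where $\Kc_p(z)=k_{i_p}(a_p+z)$ and
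\begin{equation}\label{fact}
k_i(u)=\prod_{p:\ i_p=i}H_p(u-a_p),\qquad
H_p(z)=z^{\nu_p[1]}\exp\Big(-\sum_{r\geqslant1}\frac{\nu_p[y^r]}{r\,z^r}\Big).
\end{equation}
\item[\rm(iv)] $\sum_{p:\ i_p=i}\nu_p[1]=0$ for every $i\in I$.
\end{enumerate}
A linear map is a module homomorphism if and only if it intertwines the local operators.
\end{lem}

\begin{proof}
Let $M$ be a module. The image of $\Y^0$ in $\End M$ is a product of commutative local algebras. In each of them, $k_i(u)$ is a scalar rational function with value $1$ at infinity, multiplied by the exponential of a rational function which has nilpotent coefficients and vanishes at infinity. Factoring the former and expanding the latter in partial fractions gives (i), (iv) and \eqref{fact}.

We have $x^+_i[g]=\sum_{p:\ i_p=i}\Ec_p[g(a_p+z)]$, and similarly for $x_i^-$. Finite jets of a polynomial at distinct points can be prescribed independently. Hence the second relation in \eqref{rel1} is equivalent to (iii), while \eqref{rel2} is equivalent to
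\begin{equation}\label{conj}
k_i(u)\,\Ec_q(z)\,k_i(u)^{-1}=\vp_{i,i_q}(u-a_q-z)\,\Ec_q(z),
\end{equation}
together with its version for $\Fc_q(z)$, which has the inverse factor. By \eqref{key}, the logarithmic derivative of this factor in $u$ is $\sum_{p:\ i_p=i}\ve_{pq}(u-a_p-z)^{-1}$. Taking residues gives (ii).

Conversely, given a family, define $x_i^\pm(u)$ as the sums of the prescribed polar parts and $k_i(u)$ by \eqref{fact}. Then $k_i(\infty)=1$ by (iv). By (ii), conjugation by $H_p(w)$ multiplies $\Ec_q(z)$ by $(w-z)^{\ve_{pq}}$ and $\Fc_q(z)$ by the inverse factor. This gives \eqref{conj} and its version for $\Fc_q(z)$. So $M$ is a $\wt\Y$-module, and Proposition~\ref{prop:auto} applies. The two constructions are mutually inverse and respect homomorphisms.
\end{proof}

Conditions (i) and (ii) are the same for the two algebras. We will match the conditions (iii) by rescaling $\Ec_p(z)$ and $\Fc_p(z)$. For a homomorphism $\chi:L\to\CC[[w]]^\times$ put
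\[
\wh\chi(z)=\exp\sum_{q\in\Gamma}\nu_q\big[\log\chi(q)(z-y)\big]\in(\End M)[[z]].
\]
By (i), this does not depend on the choice of logarithms and is multiplicative in $\chi$. By (ii),
\begin{equation}\label{hat}
\wh\chi(z)\,\Ec_q(y)\,\wh\chi(z)^{-1}=\chi(\al_q)(z-y)\,\Ec_q(y),
\end{equation}
with the inverse factor for $\Fc_q(y)$.

Define homomorphisms $\eta_p$ and $\varsigma$ on the generators of $L$ by
\[
\eta_p(q)(w)=\begin{cases}a_p-a_q+w&\text{if }i_q=i_p,\ q\ne p,\\ 1&\text{otherwise,}\end{cases}
\qquad
\varsigma(q)(w)=\exp\big(\pi\sqrt{-1}\,i_q(w-a_q)\big).
\]
Define $\eta_p^\circ$ in the same way from $i^\circ$ and $a^\circ$. By \eqref{fact}, $\Kc_p(z)=H_p(z)\wh\eta_p(z)$. Under (iv) we also have $k_{i0}=-\sum_{q:\ i_q=i}\nu_q[a_q+y]$, and so $\wh\varsigma(z)$ is the operator $\si$ of \eqref{sigma}. If $\Kc_p^\circ(z)$ is built from the same maps $\nu_q$ by the type $A$ version of \eqref{fact}, then
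\begin{equation}\label{omega}
\Kc^\circ_p(z)=\si^{|p|}\,\Kc_p(z)\,\wh\omega_p(z),\qquad \omega_p=\eta^\circ_p\,\eta_p^{-1}\,\varsigma^{-|p|}.
\end{equation}

\begin{lem}\label{lem:beta}
There is a bimultiplicative map $\be:L\times L\to\CC[[w]]^\times$ such that, for all $p\in\Gamma$ and $\la\in L$,
\[
\frac{\be(\la,\al_p)(-w)}{\be(\al_p,\la)(w)}=\omega_p(\la)(w),\qquad \be(\al_p,\al_p)(0)=1.
\]
\end{lem}

\begin{proof}
Put $\rho_{pq}=\omega_p(\al_q)$. By \eqref{key} and \eqref{sums},
\[
\rho_{pq}(w)=(-1)^{|p||q|}\,
\frac{\vp^\circ_{i^\circ_p,i^\circ_q}(a^\circ_p-a^\circ_q+w)}{\vp_{i_p,i_q}(a_p-a_q+w)}.
\]
Thus $\rho_{pq}(w)\rho_{qp}(-w)=1$. Moreover, $\rho_{pp}(w)$ equals $1$ if $|p|=0$, and $(1+2w)/(1-2w)$ if $|p|=1$. In both cases $\rho_{pp}(0)=1$.

Let $\Gamma_0$ be the set of triples with $0\leqslant m\leqslant3$. Up to triples whose middle entries are closer to $3/2$, the element $\al_{(j,m,\ze)}$ equals $-(j,m+2,\ze)$ if $m\geqslant2$, and $(j,m-2,\ze)$ if $m\leqslant1$. Hence $\Gamma_0$ and the $\al_q$ together form a basis of $L$. Choose a total order on $\Gamma$. For $r,r'\in\Gamma_0$ set $\be(r,r')=\be(r,\al_p)=1$ and $\be(\al_p,r)=\omega_p(r)^{-1}$, and put
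\[
\be(\al_p,\al_q)=\begin{cases}\rho_{pq}^{-1}&\text{if }p<q,\\ \rho_{pp}^{-1/2}&\text{if }p=q,\\ 1&\text{if }p>q,\end{cases}
\]
where the square root has constant term $1$. The required identity holds for each basis element $\la$, hence for all $\la$.
\end{proof}

Fix such a map $\be$. Let $A_p(z)$ and $B_p(z)$ be the series $\wh\chi(z)$ attached to $\chi(\la)(w)=\be(\la,\al_p)(-w)$ and $\chi(\la)(w)=\be(\al_p,\la)(w)$, respectively. Then \eqref{omega} becomes
\begin{equation}\label{KAB}
\Kc^\circ_p(z)=\si^{|p|}\,\Kc_p(z)\,A_p(z)\,B_p(z)^{-1}.
\end{equation}

\begin{prop}\label{prop:phi}
The formulas
\begin{equation}\label{phi}
\nu^\circ_p=\nu_p,\qquad
\Ec^\circ_p(z)=\si^{|p|}\,\Ec_p(z)\,A_p(z),\qquad
\Fc^\circ_p(z)=\Fc_p(z)\,B_p(z)^{-1}
\end{equation}
define an isomorphism of categories $\Phi:\Rep\Y\to\Rep\Y^\circ$ which is the identity on vector spaces and linear maps. On each module,
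\begin{equation}\label{cartan}
k_{i0}=k^\circ_{i0}+k^\circ_{N-i,0}\qquad\text{and}\qquad\varrho=\varrho^\circ.
\end{equation}
\end{prop}

\begin{proof}
Conditions (i) and (ii) are clearly preserved. By \eqref{hat}, moving $A_p(z)$ to the right of $\Fc_q(y)$ and moving $B_q(y)^{-1}$ to the right of $\Ec_p(z)$ produce the same factor $b^{-1}$, where $b=\be(\al_q,\al_p)(y-z)$. Also $\Fc_q(y)\si=(-1)^{|q|}\si\Fc_q(y)$. Therefore
\begin{equation}\label{EF}
\Ec^\circ_p(z)\Fc^\circ_q(y)-\Fc^\circ_q(y)\Ec^\circ_p(z)
=b^{-1}\si^{|p|}\,[\Ec_p(z),\Fc_q(y)]\,A_p(z)B_q(y)^{-1},
\end{equation}
with a supercommutator on the right. Condition (iii) says that
\[
\Res_z\Res_y\,[\Ec_p(z),\Fc_q(y)]\,G(z,y)=\delta_{pq}\Res_z\Kc_p(z)\,G(z,z)
\]
for every operator-valued power series $G$. Since $\be(\al_p,\al_p)(0)=1$, equations \eqref{KAB} and \eqref{EF} show that (iii) for $\Y$ is equivalent to (iii) for $\Y^\circ$.

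To check (iv), put $d_j=\sum_{p:\ i_p^\circ=j}\nu_p[1]$. By \eqref{sums}, this diagonalizable operator commutes with all local operators. Suppose it has a negative eigenvalue $-d$. On the corresponding eigenspace, $k^\circ_j(u)=u^{-d}+O(u^{-d-1})$, so the sum of the finite residues of $u^{d-1}k_j^\circ(u)$ is the identity. By (iii) this is a sum of ordinary commutators, which is impossible because their traces vanish. Thus all eigenvalues of all $d_j$ are nonnegative. Condition (iv) for $\Y$ reads $d_j+d_{N-j}=0$, and so $d_j=0$. By Lemma~\ref{lem:loc} we obtain a $\Y^\circ$-module.

Conversely, (iv) for $\Y^\circ$ implies (iv) for $\Y$. Since $\si$, $A_p(z)$ and $B_p(z)$ depend only on the $\nu_q$, we can solve \eqref{phi} for $\Ec_p(z)$ and $\Fc_p(z)$. The same calculation shows that this defines a $\Y$-module. Both constructions preserve homomorphisms, so they are inverse functors.

Finally, $k_{i0}-k^\circ_{i0}-k^\circ_{N-i,0}$ is diagonalizable. It commutes with the local operators because $C_{i,i_q}=C^\circ_{i,i_q^\circ}+C^\circ_{N-i,i_q^\circ}$. Its eigenspaces are thus submodules for both algebras, and each of its three terms has trace zero on them. Hence it vanishes. The equality $\varrho=\varrho^\circ$ follows.
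\end{proof}

\section{Tensor products}\label{sec:tp}

Let $M$ and $M'$ be finite-dimensional modules and let $s$ be a formal variable. Write $M(s)$ for $M[[s]]$ with the action twisted by $u\mapsto u-s$, and put $W=M(s)\ot M'$. Each quotient $W/s^rW$ is finite-dimensional. Passing to the inverse limit defines $\CC[[s]]$-linear local operators on $W$, and also the module $\Phi(W)$.

Put $\KK=\CC((s))$. The degree of an operator on $M\ot M'$ will refer to $\varrho\ot1$. A Laurent series evaluated at $z\pm s$ is expanded as a power series in $z$ over $\KK$. The following proposition holds for both algebras. In type $A$ it is a form of the comparison of coproducts in \cite{gtw:mr}.

\begin{prop}\label{prop:U}
There is an operator $U\in\End(M\ot M')\ot\KK$, natural in $M$ and $M'$ and equal to $1$ plus terms of positive degree, such that the local operators of $W$ satisfy
\begin{align*}
U^{-1}\nu_p[g]\,U&=\nu_p[g(y+s)]\ot1+1\ot\nu_p[g],\\
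U^{-1}\Ec_p[g]\,U&=\Res_z\Big(g(z)\,\si^{|p|}\ot\Ec_p(z)+g(z+s)\,\Ec_p(z)\ot\Kc_p(z+s)\Big),\\
U^{-1}\Fc_p[g]\,U&=\Res_z\Big(g(z+s)\,\Fc_p(z)\ot1+g(z)\,\si^{|p|}\Kc_p(z-s)\ot\Fc_p(z)\Big).
\end{align*}
In type $A$ the factors $\si^{|p|}$ are omitted.
\end{prop}

\begin{proof}
Extend scalars to $\KK$. By Lemma~\ref{lem:cop}, $k_i(u)$ acts on $W$ as $k_i(u-s)\ot k_i(u)$ plus terms of positive degree. So these two commuting families have the same joint eigenvalues $\Psi=(\gamma_i(u-s)\gamma'_i(u))_{i\in I}$, where $\gamma$ and $\gamma'$ are joint eigenvalues on $M$ and $M'$. Their components are rational functions over $\CC$ with value $1$ at infinity. Hence $\Psi$ determines both $\gamma$ and $\gamma'$, and in particular the eigenvalues of $\varrho\ot1$ and $1\ot\varrho$.

Let $\Pi_\Psi$ and $\Pi^0_\Psi$ be the projectors onto the generalized eigenspaces of the two families. Then $\Pi_\Psi$ equals $\Pi_\Psi^0$ plus terms of positive degree. Put
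\begin{equation}\label{U}
U=\sum_\Psi\Pi_\Psi\,\Pi^0_\Psi.
\end{equation}
This operator is natural and equals $1$ plus terms of positive degree. The operator $U^{-1}k_i(u)U$ preserves the image of each $\Pi^0_\Psi$. It therefore has degree zero and equals $k_i(u-s)\ot k_i(u)$.

The rationality argument and relation \eqref{conj} remain valid over $\overline\KK$. So the polar part of $U^{-1}x_j^\pm(u)U$ at a point $a\in\overline\KK$ sends the generalized eigenspace of $\Psi$ to that of $(\Psi_i(u)\vp_{ij}(u-a)^{\pm1})_{i\in I}$. If this polar part is nonzero, there are two possibilities. Either $a\in\CC$, and then $\gamma$ is unchanged and the degree is $0$; or $a\in s+\CC$, and then $\gamma'$ is unchanged and the degree is $\pm1$.

Let $U_1$ be the degree one component of $U$. By Lemma~\ref{lem:cop}, the components of $U^{-1}x^+_j(u)U$ of degrees $0$ and $1$ are
\[
\si^{|j|}\ot x_j^+(u)\qquad\text{and}\qquad
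x_j^+(u-s)\ot k_j(u)+[\si^{|j|}\ot x_j^+(u),U_1].
\]
The commutator has no poles in $s+\CC$. Similarly, the components of $U^{-1}x^-_j(u)U$ of degrees $-1$ and $0$ are
\[
x_j^-(u-s)\ot1\qquad\text{and}\qquad
\si^{|j|}k_j(u-s)\ot x_j^-(u)+[x_j^-(u-s)\ot1,U_1],
\]
and this commutator has no poles in $\CC$. We have now found all the polar parts.

It remains to express the local operators through them. Let $\psi(u)$ be one of $x_i^\pm(u)$ and $k_i'(u)k_i(u)^{-1}$, acting on $W$, where $i=i_p$. Choose a monic $D\in\CC[u]$ with $D(a_p)=0$ such that $D(u)D(u-s)\psi(u)$ is a polynomial. Modulo any power of $s$, the poles of $\psi(u)$ are roots of $D$. Choose polynomials $g_r(u)$ which agree to order $r$ with $g(u-a_p)$ at $a_p$, and with $0$ at the other roots of $D$. As $r\to\infty$, the coefficient of $u^{-1}$ in $g_r(u)\psi(u)$ converges $s$-adically to the corresponding local operator. Computed over $\KK$ as a sum of residues, it converges to the sum of the residues of $g(u-a_p)\psi(u)$ at $a_p$ and $a_p+s$. This gives the three formulas.
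\end{proof}

Now let $M$ and $M'$ be $\Y$-modules. Put $W^\circ=\Phi(M)(s)\ot\Phi(M')$, and let $U$ and $U^\circ$ be the operators \eqref{U} for $W$ and $W^\circ$. By \eqref{cartan}, the two notions of degree agree. Define
\[
Z=\exp\sum_{p,q\in\Gamma}(\nu_p\ot\nu_q)\big[\log\be(p,q)(y_1+s-y_2)\big],
\qquad J(s)=U\,Z\,(U^\circ)^{-1},
\]
where $\nu_p$ is applied to $y_1$ and $\nu_q$ to $y_2$. The operator $Z$ has degree zero and is invertible over $\CC[[s]]$.

\begin{prop}\label{prop:J}
The operator $J(s)$ and its inverse have no pole at $s=0$, and $J(s)$ is an isomorphism of $\Y^\circ$-modules $W^\circ\to\Phi(W)$.
\end{prop}

\begin{proof}
We first work over $\KK$. By Proposition~\ref{prop:U}, any series $\wh\chi(z)$ acting on $W$ satisfies $U^{-1}\wh\chi(z)U=\wh\chi(z-s)\ot\wh\chi(z)$. Substitute this and the other formulas of that proposition into \eqref{phi}; the resulting sums converge $s$-adically. Using \eqref{KAB} and $\si^2=1$, we find that on $\Phi(W)$
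\begin{align*}
U^{-1}\Ec^\circ_p[g]\,U=\Res_z\Big(&g(z)\,A_p(z-s)\ot\Ec^\circ_p(z)\\
&+g(z+s)\,\Ec^\circ_p(z)\ot\Kc^\circ_p(z+s)B_p(z+s)\Big),\\
U^{-1}\Fc^\circ_p[g]\,U=\Res_z\Big(&g(z+s)\,\Fc^\circ_p(z)\ot B_p(z+s)^{-1}\\
&+g(z)\,\Kc^\circ_p(z-s)A_p(z-s)^{-1}\ot\Fc^\circ_p(z)\Big).
\end{align*}
On the other hand, condition (ii) gives
\[
Z\,(\Ec^\circ_p(z)\ot1)\,Z^{-1}=\Ec^\circ_p(z)\ot B_p(z+s),\qquad
Z\,(1\ot\Ec^\circ_p(z))\,Z^{-1}=A_p(z-s)\ot\Ec^\circ_p(z),
\]
with the inverse factors for $\Fc^\circ_p(z)$. So conjugation by $Z^{-1}$ removes all the factors $A_p$ and $B_p$ above. What remains are the formulas of Proposition~\ref{prop:U} for $W^\circ$. Hence $J(s)$ intertwines the two actions of $\Y^\circ$ over $\KK$.

Write $Z^{-1}J(s)=\sum_{d\geqslant0}J_d$, where $J_d$ has degree $d$ and $J_0=1$. We show by induction on $d$ that $J_d$ has no pole. For $j\in I^\circ$, the element $\mathsf f=\mathsf f^\circ_j$ acts on $W^\circ$ as $\mathsf f\ot1+1\ot\mathsf f$. Define $S$ by
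\[
\Big(\sum_d J_d\Big)(\mathsf f\ot1+1\ot\mathsf f)=S\,\Big(\sum_d J_d\Big).
\]
Then $S=\mathsf f\ot1+\sum_{d\geqslant0}S_d$, with $S_d$ of degree $d$. Moreover, $ZSZ^{-1}$ is the action of $\mathsf f$ on $\Phi(W)$, so $S$ has entries in $\CC[[s]]$. Comparing the components of degree $d-1$, we get
\[
[J_d,\mathsf f\ot1]=\sum_{l=0}^{d-1}S_{d-1-l}\,J_l-J_{d-1}(1\ot\mathsf f).
\]
The right hand side has no pole by the induction hypothesis. So the polar part of $J_d$ commutes with $\mathsf f_j^\circ\ot1$ for every $j$. It has positive degree, and it vanishes by Lemma~\ref{lem:van}. Thus $Z^{-1}J(s)$ is a unipotent operator over $\CC[[s]]$, which completes the proof.
\end{proof}

Setting $s=0$, we obtain natural isomorphisms of $\Y^\circ$-modules
\[
J_{M,M'}:\Phi(M)\ot\Phi(M')\to\Phi(M\ot M').
\]
All local operators vanish on the trivial module. So $\Phi$ preserves this module, and $J_{M,M'}$ is the identity if $M$ or $M'$ is trivial.

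\begin{prop}\label{prop:assoc}
For all finite-dimensional $\Y$-modules $M_1,M_2,M_3$,
\[
J_{M_1\ot M_2,M_3}\,(J_{M_1,M_2}\ot1)=J_{M_1,M_2\ot M_3}\,(1\ot J_{M_2,M_3}).
\]
\end{prop}

\begin{proof}
Give operators on $M_1\ot M_2\ot M_3$ the bidegree $(d,d')$, where $d$ is the degree in the first factor and $d'$ is the total degree in the first two factors. Let $\mathcal A$ be the algebra of operators all of whose components have $d,d'\geqslant0$. Taking the $(0,0)$ component is a homomorphism on $\mathcal A$.

We claim that both sides lie in $\mathcal A$ and have the same $(0,0)$ component. By naturality, the left hand side is the value at $s=0$ of
\[
U\,Z\,(J_{M_1,M_2}\ot1)\,(U^\circ)^{-1}.
\]
Here $U$ and $Z$ belong to the pair $(M_1\ot M_2,M_3)$, and $U^\circ$ to the pair $(\Phi(M_1)\ot\Phi(M_2),\Phi(M_3))$. By Lemma~\ref{lem:cop} and coassociativity, the commuting families used in \eqref{U} lie in $\mathcal A\ot\KK$. Hence so do $U$ and $(U^\circ)^{-1}$, and their $(0,0)$ components equal $1$. By the same lemma, $\nu_p[g]$ acts on $M_1\ot M_2$ as $\nu_p[g]\ot1+1\ot\nu_p[g]$ plus terms of positive degree. It follows that the left hand side lies in $\mathcal A$ and has $(0,0)$ component $Z_{12}Z_{13}Z_{23}$, where the commuting operators $Z_{ab}$ are the values at $s=0$ of $Z$ for the pairs $(M_a,M_b)$. The same argument applies to the right hand side, and the claim follows.

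The two sides therefore differ by an automorphism $G\in\mathcal A$ of the module $\Phi(M_1)\ot\Phi(M_2)\ot\Phi(M_3)$ with $(0,0)$ component $1$. As $G$ commutes with $\varrho$, its component of bidegree $(d,d')$ has degree $-d'$ in the third factor.

Let $G_0$ be the sum of the components with $d=0$. Since $G$ commutes with the primitive elements $\mathsf e_j^\circ$, the operator $G_0$ commutes with $1\ot\mathsf e^\circ_j\ot1+1\ot1\ot\mathsf e^\circ_j$. If $G_0\ne1$, then the nonzero component of $G_0-1$ with the least $d'$ commutes with all $1\ot1\ot\mathsf e^\circ_j$ and has negative degree in the third factor. This contradicts Lemma~\ref{lem:van}, so $G_0=1$. If now $G\neq1$, then the nonzero part of $G-1$ with the least $d$ has $d>0$ and commutes with all $\mathsf f^\circ_j\ot1\ot1$. This again contradicts Lemma~\ref{lem:van}. Hence $G=1$.
\end{proof}

Propositions~\ref{prop:phi}, \ref{prop:J} and \ref{prop:assoc} show that $(\Phi,J)$ is a monoidal equivalence. By \eqref{center}, an $\X$-module is a $\Y$-module together with a series $c(u)$ whose coefficients are commuting module endomorphisms. The same is true for $\X^\circ$. Extend $\Phi$ by letting $c^\circ(u)$ act as $c(u)$. By naturality, $J_{M,M'}$ commutes with $c(u)\ot c(u)$, so the extension is also a monoidal equivalence. This proves the first two assertions of the Main Theorem.

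\section{Highest weight representations}\label{sec:hw}

In terms of the currents, a highest vector $\xi$ of weight $\la(u)$ satisfies
\[
x_i^+(u)\,\xi=0,\qquad k_i(u)\,\xi=\frac{\la_{i+1}(u_i)}{\la_i(u_i)}\,\xi,\qquad u_i=u+(i-1)/2;
\]
see \cite{mr:gg} and \cite[Ch.~3]{m:yc}. By \eqref{fact} and \eqref{phi}, the modules $M$ and $\Phi(M)$ have the same highest vectors.

By Drinfeld's theorem, the finite-dimensional irreducible $\Y^\circ$-modules are exactly the irreducible highest weight modules satisfying \eqref{drin} for some monic $P_1^\circ(u),\dots,P^\circ_{2n}(u)$; see \cite{d:nr} and \cite[Sec.~3.4]{m:yc}. Let $\Phi(M)$ be such a module, and write
\[
P^\circ_j(u_j)=\prod_{p:\ i^\circ_p=j}(u-a^\circ_p)^{l_p}.
\]
On the highest vector, $\nu_p[g]$ acts by $(l_{p^+}-l_p)\,g(0)$, where $(j,m,\ze)^+=(j,m+2,\ze)$. Since $a_{p^+}=a_p+1$, formula \eqref{fact} shows that $M$ satisfies \eqref{drin} with
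\[
P_i(u_i)=\prod_{p:\ i_p=i}(u-a_p)^{l_p}.
\]
Separating the factors with $i_p^\circ=i$ from those with $i^\circ_p=N-i$ gives \eqref{unfold}. This finishes the proof of the Main Theorem. Since the correspondence between the tuples of polynomials is bijective, we have also recovered the classification in \cite{m:ry}.

We conclude with two applications. The first provides a substitute for evaluation modules.

\begin{cor}\label{cor:ev}
Let $\mu_1\geqslant\dots\geqslant\mu_N$ be integers, and define $P_i(u)$ by \eqref{unfold} with
\[
Q_j(u)=(u-\mu_{j+1}-1)(u-\mu_{j+1}-2)\cdots(u-\mu_j).
\]
The irreducible $\Y(\osp_{1|2n})$-module with these Drinfeld polynomials can be realized on the irreducible $\gl_N$-module of highest weight $\mu$. Its dimension is
\[
\prod_{1\leqslant j<l\leqslant N}\frac{\mu_j-\mu_l+l-j}{l-j},
\]
and the $k_i(u)$ are diagonal in the Gelfand--Tsetlin basis.
\end{cor}

\begin{proof}
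The evaluation map $t^\circ_{ij}(u)\mapsto\delta_{ij}-E_{ij}u^{-1}$ makes this $\gl_N$-module an irreducible $\Y^\circ$-module with Drinfeld polynomials $Q_j(u)$. The $k^\circ_j(u)$ are diagonal in the Gelfand--Tsetlin basis \cite[Ch.~5]{m:yc}, and hence so are the $\nu_p[g]$. Now apply $\Phi^{-1}$.
\end{proof}

For $n=1$ and $\mu=(r,0,0)$ this gives the dimension $\binom{r+2}{2}$ of the elementary modules found in \cite{m:ro}.

Let $V_i(a)$ be the fundamental module with $P_i(u_i)=u-a$ and all other Drinfeld polynomials equal to $1$.

\begin{cor}\label{cor:fund}
The module $V_i(a)$ has dimension $\binom{2n+1}{i}$. A tensor product of fundamental $\Y(\osp_{1|2n})$-modules is reducible if and only if two of its factors $V_i(a)$ and $V_l(b)$, taken in some order, satisfy
\[
a-b\in\Big\{\frac{|i-l|}{2}+r,\ \ \frac{2n+1-i-l}{2}+r\ \Big|\ r=1,\dots,\min(i,l)\Big\}.
\]
\end{cor}

\begin{proof}
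Write $(i,a)=(i_p,a_p)$ and $(l,b)=(i_q,a_q)$, with $p=(j,m,\ze)$ and $q=(h,m',\ze')$. Then $\Phi(V_i(a))=V^\circ_j(a^\circ_p)$ is an evaluation module on $\Lambda^j\CC^N$, which gives the dimension. By \cite{nt:it}, a tensor product of such modules is irreducible if and only if all pairwise products are. By \cite{cp:yr}, the product $V^\circ_j(a_p^\circ)\ot V^\circ_h(a^\circ_q)$ is reducible if and only if
\[
\pm(a_p^\circ-a_q^\circ)=|j-h|/2+r\qquad\text{for an integer}\quad 1\leqslant r\leqslant\min(j,h,N-j,N-h);
\]
see also \cite[Ch.~6]{m:yc} for both facts. This minimum equals $\min(i,l)$. Both this condition and the one in the corollary force $\ze=\ze'$. In that case $a-b=a_p^\circ-a_q^\circ\in|j-h|/2+\ZZ$. Finally, $|j-h|$ is one of the numbers $|i-l|$ and $N-i-l$, which have opposite parities. So the two conditions agree.
\end{proof}

\begin{remark}
Lemma~\ref{lem:van} uses finite-dimensionality and the absence of isotropic simple roots. We make no claim about infinite-dimensional modules or about the other orthosymplectic Yangians.
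\end{remark}

\begin{thebibliography}{99}

\bibitem{aacfr:rp}
D. Arnaudon, J. Avan, N. Cramp\'e, L. Frappat and E. Ragoucy,
{\it $R$-matrix presentation for super-Yangians $Y({\rm osp}(m|2n))$},
J. Math. Phys. {\bf 44} (2003), 302--308.

\bibitem{bk:pp}
J. Brundan and A. Kleshchev,
{\it Parabolic presentations of the Yangian $Y(\gl_n)$},
Comm. Math. Phys. {\bf 254} (2005), 191--220.

\bibitem{cp:yr}
V. Chari and A. Pressley,
{\it Yangians: their representations and characters},
Acta Appl. Math. {\bf 44} (1996), 39--58.

\bibitem{d:nr}
V. G. Drinfeld,
{\it A new realization of Yangians and quantized affine algebras},
Soviet Math. Dokl. {\bf 36} (1988), 212--216.

\bibitem{ekp:wf}
B. Enriquez, S. Khoroshkin and S. Pakuliak,
{\it Weight functions and Drinfeld currents},
Comm. Math. Phys. {\bf 276} (2007), 691--725.

\bibitem{ft:oy}
R. Frassek and A. Tsymbaliuk,
{\it Orthosymplectic Yangians},
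{\tt arXiv:2311.18818}.

\bibitem{gt:ya}
S. Gautam and V. Toledano Laredo,
{\it Yangians, quantum loop algebras, and abelian difference equations},
J. Amer. Math. Soc. {\bf 29} (2016), 775--824.

\bibitem{gt:mt}
S. Gautam and V. Toledano Laredo,
{\it Meromorphic tensor equivalence for Yangians and quantum loop algebras},
Publ. Math. IH\'ES {\bf 125} (2017), 267--337.

\bibitem{gtw:mr}
S. Gautam, V. Toledano Laredo and C. Wendlandt,
{\it The meromorphic $R$-matrix of the Yangian},
{\tt arXiv:1907.03525}.

\bibitem{hl:fd}
B. Huang and K. Lu,
{\it Finite-dimensional irreducible representations of the super Yangians of types B and D},
{\tt arXiv:2612.03857}.

\bibitem{m:yc}
A. Molev,
{\it Yangians and classical Lie algebras},
Mathematical Surveys and Monographs, 143. AMS, Providence, RI, 2007.

\bibitem{m:ro}
A. Molev,
{\it Representations of the orthosymplectic Yangian},
{\tt arXiv:2108.10104}.

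\bibitem{m:ry}
A. Molev,
{\it Representations of the Yangians associated with Lie superalgebras $\osp(1|2n)$},
{\tt arXiv:2109.02361}.

\bibitem{m:ac}
A. Molev,
{\it Representations of the super Yangians of types $A$ and $C$},
{\tt arXiv:2110.12784}.

\bibitem{m:rd}
A. Molev,
{\it Representations of the super-Yangian of type $D(n,m)$},
{\tt arXiv:2407.00076}.

\bibitem{mr:gg}
A. Molev and E. Ragoucy,
{\it Gaussian generators for the Yangian associated with the Lie superalgebra $\osp(1|2m)$},
{\tt arXiv:2302.00977}.

\bibitem{mr:rb}
A. Molev and E. Ragoucy,
{\it Representations of the super-Yangian of type $B(n,m)$},
{\tt arXiv:2311.12479}.

\bibitem{nt:it}
M. Nazarov and V. Tarasov,
{\it On irreducibility of tensor products of Yangian modules associated with skew Young diagrams},
Duke Math. J. {\bf 112} (2002), 343--378.

\bibitem{t:ab}
Z. Tsuboi,
{\it Analytic Bethe ansatz and functional relations related to tensor-like representations of type II Lie superalgebras $B(r|s)$ and $D(r|s)$},
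J. Phys. A {\bf 32} (1999), 7175--7206.

\bibitem{t:fq}
Z. Tsuboi,
{\it Folding QQ-relations and transfer matrix eigenvalues: towards a unified approach to Bethe ansatz for super spin chains},
{\tt arXiv:2309.16660}.

\end{thebibliography}
\end{document}
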